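\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Ex}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\ft}{\mathfrak t}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{Absence of ballistic transport for linear time-dependent PDEs in random media}
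\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Homogenization predicts that long waves cross a random composite at a positive effective speed. We prove that the true asymptotic speed is zero. For Maxwell's equations, and for the acoustic wave equation in dimension $d\ge2$, in Poisson two-phase media of arbitrary contrast, almost surely every solution of finite energy spreads sublinearly in time. For data with almost every microscopic carrier wave vector we deduce a strong two-scale approximation in which the energy does not move. The same operator-theoretic argument shows that the Anderson model has no ballistic transport, in any dimension and for any non-degenerate single-site distribution. For Cauchy disorder of width $\lambda$ we prove that the mean square displacement is at most $4dt/\lambda$ at all times $t$.
\end{abstract}

\noindent\textbf{Keywords:} stochastic homogenization, unfolding, ballistic transport, Maxwell's equations, Anderson model

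\tableofcontents

\section{Introduction}

This paper determines the asymptotic speed of waves in a class of static random media. It is zero at every frequency, however weak the disorder. The proof joins three ingredients: the ergodic theorem for operator algebras, boundary values of resolvents, and local modifications of the medium.

Many conservative evolutionary equations in the sense of Picard \cite{Pic} have the form
\begin{equation}\label{eq:main}
M(\tau_{x/\eps}\omega)\,\partial_tu+\sum_{j=1}^dA_j\partial_ju=0 ,
\end{equation}
with constant symmetric matrices $A_j$ and a stationary, positive definite coefficient $M$. Neukamm, Varga and Waurick \cite{NVW} combine Picard's framework with stochastic unfolding. They obtain homogenization and corrector results for Maxwell's equations and the wave equation, also in the presence of dissipation. Their norms carry an exponential weight in time, and they point out that this hides the long-time behaviour. Moreover, their data do not oscillate on the scale of the microstructure. Behind both restrictions lies the same question: \emph{does a random medium carry energy at a positive speed over arbitrarily many microscopic lengths?}

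For periodic media the answer is yes, and the speeds are the Bloch group velocities \cite{AK,GMMP}. For random media, low-frequency waves are ballistic on long but finite time intervals \cite{BG,DGR}; see \cite{DG} for a discussion of what is expected afterwards. At weak disorder, kinetic and diffusive behaviour has been derived up to times that are a negative power of the coupling constant \cite{LS,ESY,BDH}. Diffusion at all times is known for potentials that fluctuate in time \cite{KS}.

For static disorder, sub-ballistic bounds at infinite time have come from localization. Point spectrum excludes ballistic motion \cite{Sim}, and it occurs in one dimension, at large disorder and near band edges \cite{AW,FK}. Point spectrum at every disorder was recently announced for the planar Anderson model with uniform potentials \cite{O2}. This route is not available in general: absolutely continuous spectrum has been announced for $d\ge3$ and weak disorder \cite{O1}. On trees, extended states are in fact ballistic \cite{Kle}. To our knowledge, no upper bound better than the ballistic one has been proved at infinite time for the weakly disordered Anderson model in $d\ge3$, or for classical waves of arbitrary frequency in $d\ge2$.

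We prove such bounds without determining the spectral type. The argument may be read as a higher-dimensional counterpart of Kotani's theory \cite{Kot}, in which ballistic transport takes the place of absolutely continuous spectrum. Lemma \ref{lem:sing} is related to the one-dimensional inequality of Deift and Simon \cite{DS}. Rank-one comparison of Anderson operators is the basic tool of \cite{JL}. The diffusive bound for Cauchy disorder has a separate proof. It uses Lloyd's averaging identity \cite{Llo} in the form of a characteristic flow, as in random matrix theory \cite{SW}, and is motivated by B\"uttiker's voltage probes \cite{But}.

\medskip\noindent\textbf{Structure of the paper.} Section \ref{sec:mot} describes the results in concrete cases. Section \ref{sec:set} constructs the asymptotic velocity and gives a local criterion for it to vanish. Section \ref{sec:lat} treats lattice operators. Section \ref{sec:evo} treats the systems \eqref{eq:main} and their homogenization at high frequency. Section \ref{sec:ex} verifies the assumptions for specific media and equations.

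\subsection{Motivation: Waves in a random composite}\label{sec:mot}

Place unit balls at the points of a Poisson process in $\R^3$. Let the permittivity $a$ and the permeability $b$ take positive values $(a_1,b_1)$ on the union of the balls and $(a_2,b_2)\ne(a_1,b_1)$ elsewhere. Consider Maxwell's equations for $u=(v,w)$,
\begin{equation}\label{eq:maxwell}
a\,\partial_tv-\curl w=0,\qquad b\,\partial_tw+\curl v=0 .
\end{equation}
We show in Corollary \ref{cor:maxwell} that, almost surely, \emph{every} solution of finite energy satisfies
\begin{equation}\label{eq:sub}
\lim_{t\to\infty}\int_{|x|>ct}|u(t,x)|^2\,dx=0\qquad\text{for all }c>0 .
\end{equation}
The propagating solutions of the homogenized system send all their energy into such a region. Hence the limits $\eps\to0$ and $t\to\infty$ do not commute, and no effective equation with non-vanishing group velocity is valid for all times.

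The same fact is visible at macroscopic times of order one if the data oscillate. For almost every $k$, the solution of \eqref{eq:main} with initial value $e^{ik\cdot x/\eps}u_0(x,\tau_{x/\eps}\omega)$ has a mean energy density that becomes independent of time as $\eps\to0$ (Theorem \ref{thm:hom}).

For the Anderson model $H$ on $\Z^d$ with any i.i.d.\ potential that is not deterministic, we obtain
\[
\sum_x|x|^2\,|e^{-itH}(x,0)|^2=o(t^2)\qquad\text{almost surely}
\]
(Theorem \ref{thm:anderson}). If the potential is Cauchy distributed with width $\lambda$, the expectation of this sum is at most $4dt/\lambda$, and the Kubo conductivity is finite at every energy (Theorem \ref{thm:lloyd}).

The idea is as follows. Stationarity forces the velocity of a wave in the distant future to equal its velocity in the distant past. This holds for every typical medium, hence also after a local modification. But a small additional scatterer couples each wave to its time reverse, which has the opposite velocity. The two facts are compatible only if the velocity is zero.

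\section{The operator-theoretic setting for transport}\label{sec:set}

Let $\G$ be $\R^d$ or $\Z^d$, with Lebesgue or counting measure $|\cdot|$. Put $\HH=L^2(\G;\C^N)$ and $\Box=[0,1)^d\cap\G$. Let $(\Omega,\Sigma,\mathbb P)$ be a countably generated probability space with a jointly measurable, measure preserving action $(\tau_x)_{x\in\G}$. Ergodicity is not needed. Scalar products are linear in the second argument, and $\|\cdot\|_1$, $\|\cdot\|_2$ denote the trace and Hilbert--Schmidt norms. We consider two classes of self-adjoint operators $H=H_\omega$.

\paragraph{Wave systems.} Here $\G=\R^d$ and $D=-i\nabla$. The matrices $A_j$ are real and symmetric, and $A(\xi)=\sum_j\xi_jA_j$ has constant rank for $\xi\ne0$. The coefficient $M_\omega(x)=M(\tau_x\omega)$ is real, symmetric, bounded and uniformly positive definite. There is a diagonal matrix $\Theta$ with entries $\pm1$ such that
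\[
\Theta A_j=-A_j\Theta,\qquad \Theta M=M\Theta .
\]
This is the block structure used in \cite{NVW}. We set
\[
H=M^{-1/2}A(D)M^{-1/2},\qquad \CC f=\Theta\bar f .
\]
The solution of \eqref{eq:main} with $\eps=1$ is $u(t)=M^{-1/2}e^{-itH}M^{1/2}u(0)$.

\paragraph{Lattice operators.} Here $\G=\Z^d$, $N=1$, $V$ is a real random variable, and
\begin{equation}\label{eq:lattice}
(H_\omega f)(x)=\sum_{|e|=1}f(x+e)+V(\tau_x\omega)f(x),\qquad \CC f=\bar f .
\end{equation}

\paragraph{Currents.} For a bounded real function $w$ define the self-adjoint operator $J_j[w]$ by
\[
J_j[w]=wM^{-1/2}A_jM^{-1/2},\qquad\text{respectively}\qquad
\langle f,J_j[w]f\rangle=-2\sum_xw(x)\Im\big(\overline{f(x)}f(x+e_j)\big).
\]
Put $J_j=J_j[1]$. On the lattice, $\partial_j$ denotes the forward difference. In both classes, bounded real Lipschitz functions $\phi$ preserve the domain of $H$, and
\begin{equation}\label{eq:comm}
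i[H,\phi]=\sum_jJ_j[\partial_j\phi],\qquad \|J_j[w]\|\le C\|w\|_\infty,\qquad \CC H\CC=H,\qquad \CC J_j\CC=-J_j .
\end{equation}
The time averages of the current satisfy
\begin{equation}\label{eq:avg}
J_j^t:=\frac1t\int_0^te^{isH}J_je^{-isH}\,ds,\qquad \big\|[e^{isH},J_j^t]\big\|\le \frac{C|s|}t .
\end{equation}
Applying \eqref{eq:comm} to truncations of $x_j$ gives
\[
x_je^{-itH}f=e^{-itH}(x_jf+tJ_j^tf)\qquad\text{whenever }f,\ x_jf\in\HH .
\]

\begin{definition}
The operator $H_\omega$ is \emph{sub-ballistic} if $J_j^t\to0$ strongly as $t\to\infty$ for every $j$.
\end{definition}

In this case $\|\,|x|e^{-itH}f\|=o(t)$ whenever $f,|x|f\in\HH$. By density, \eqref{eq:sub} then holds for all data in $\HH$.

\paragraph{Covariant operators.} Let $(U_xf)(y)=f(x+y)$. Consider the essentially bounded measurable families $X=(X_\omega)$ of operators on $\HH$ such that, for each $x$, almost surely $X_{\tau_x\omega}=U_xX_\omega U_x^*$. They form a von Neumann algebra $\mathfrak A$ on $L^2(\Omega;\HH)$. The trace per unit volume $\ft(X)=\Ex\tr(\one_\Box X\one_\Box)$ is a faithful normal trace on $\mathfrak A$; see, e.g., \cite{LPV}. For bounded measurable $\Lambda\subset\G$,
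\begin{equation}\label{eq:trace}
\Ex\|X\one_\Lambda\|_2^2=|\Lambda|\,\ft(X^*X)=|\Lambda|\,\ft(XX^*).
\end{equation}

A \emph{window} is a compact interval $I\subset\R\setminus\{0\}$. We fix a window and a direction, say $j=1$, and write $P=\one_I(H)$, $J=J_1$, $J^t=J_1^t$.

\begin{lemma}\label{lem:HS}
For bounded $\Lambda$, the norm $\|P\one_\Lambda\|_2$ is bounded uniformly in $\omega$. In particular $\ft(P)<\infty$.
\end{lemma}

\begin{proof}
On the lattice this is trivial. For a wave system choose a Schwartz function $\theta$ with compactly supported Fourier transform, $\theta(0)=0$, and $|\theta|\ge1$ on $I$. By finite speed of propagation, $\|\theta(H)\one_\Lambda\|_2=\|\theta(H_\#)\one_\Lambda\|_2$, where $H_\#$ is the corresponding operator on a large torus. It therefore suffices to show that the spectral subspace of $H_\#$ for $[-r,r]\setminus\{0\}$ has dimension at most $C(1+r)^d$.

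Let $f$ belong to this subspace. Put $u=M^{-1/2}f$, and let $u'$ be the component of $u$ orthogonal to $\ker A(D)$. Since $Mu\perp\ker A(D)$, we have $\langle Mu,u\rangle=\langle Mu,u'\rangle$, so $\|u\|\le C\|u'\|$. By the constant rank condition,
\[
\|\nabla u'\|\le C\|A(D)u\|\le Cr\|u'\| .
\]
Thus $f\mapsto u'$ is injective, and its range contains no non-zero function whose Fourier modes all exceed $Cr$ in length. This gives the dimension bound.
\end{proof}

We use the following ergodic theorem of Lance \cite{Lan}. Let $\alpha$ be an automorphism of a von Neumann algebra that preserves a faithful normal state $\varrho$. For every element $X$ there is an element $\hat X$ with the following property. For each $\delta>0$ there is a projection $p$ in the algebra with $\varrho(1-p)<\delta$ and $\|(n^{-1}\sum_{m=0}^{n-1}\alpha^mX-\hat X)p\|\to0$.

\begin{lemma}[Asymptotic velocity]\label{lem:Q}
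There is a self-adjoint $Q=PQP\in\mathfrak A$, commuting with $H$, such that:
\begin{enumerate}
\item[(a)] there are projections $p_n\le P$ in $\mathfrak A$ with $\ft(P-p_n)\to0$ and $\lim_{t\to\infty}\|(PJ^tP-Q)p_n\|=0$ for every $n$;
\item[(b)] $\ft(|PJ^tP-Q|^2)\to0$ as $t\to\infty$;
\item[(c)] $\ft(Q^3J)=\ft(Q^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $P\ne0$. Apply Lance's theorem to $P\mathfrak AP$, the state $\ft/\ft(P)$, conjugation by $e^{iH}$, and $X=PJ^1P$. Since $\|J^t-J^{\lfloor t\rfloor}\|\le C/t$, this gives (a). The operators $J^t$ are uniformly bounded, so (a) implies (b). By (b), $Q$ is self-adjoint. By (b) and \eqref{eq:avg}, it commutes with all $e^{isH}$. Hence $\ft(Q^3J)=\ft(Q^3J^t)\to\ft(Q^4)$.
\end{proof}

The next lemma says that outgoing and incoming waves have the same velocity. Its proof uses the Birman--Entina theorem \cite[Section 6.1]{Yaf}: if $X_1,X_2$ are Hilbert--Schmidt and $H$ is self-adjoint, then $X_1(H-E\mp i\eta)^{-1}X_2$ converges in Hilbert--Schmidt norm as $\eta\downarrow0$, for almost every $E$.

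\begin{lemma}[Balance]\label{lem:balance}
There is a sequence $\eta_n\downarrow0$ with the following property. Write $R_n=(H-E-i\eta_n)^{-1}$. For almost every $E\in I$ there is an event $\Omega_E$ of probability one on which, for every bounded $\Lambda$, the norm limits
\begin{equation}\label{eq:balance}
g=\lim_n\one_\Lambda R_n\one_\Lambda,\qquad
q=\lim_n\eta_n\one_\Lambda R_n^*JR_n\one_\Lambda=\lim_n\eta_n\one_\Lambda R_nJR_n^*\one_\Lambda
\end{equation}
exist, and the last two agree. Almost surely, for $f,f'$ supported in $\Lambda$, the function $E\mapsto\pi^{-1}\langle f,qf'\rangle$ is the density of the absolutely continuous part of the measure $\langle f,Q\one_{(\cdot)}(H)f'\rangle$.
\end{lemma}

\begin{proof}
Let $z=E\pm i\eta$ with either sign. Put $R=(H-z)^{-1}$ and $S=PR\one_\Lambda$. For fixed $t$ we decompose
\[
PJP-Q=i[H,Y]+Z,\qquad Y=-\frac1t\int_0^t(t-s)\,e^{isH}PJPe^{-isH}\,ds,\qquad Z=PJ^tP-Q .
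\]
Since $\eta\int_\R RR^*\,dE=\pi$, identity \eqref{eq:trace} gives
\begin{equation}\label{eq:two}
\Ex\int_\R\eta\|S\|_2^2\,dE=\pi|\Lambda|\,\ft(P),\qquad \Ex\int_\R\eta\|ZS\|_2^2\,dE=\pi|\Lambda|\,\ft(Z^2).
\end{equation}
Write $[H,Y]=(H-\bar z)Y-Y(H-z)+(\bar z-z)Y$. As $\|(H-z)S\|\le1$ and $\eta\|S\|\le1$, we get $\|S^*[H,Y]S\|\le4\|Y\|\|S\|$. By \eqref{eq:two} and the Cauchy--Schwarz inequality,
\[
\Ex\int_I\eta\,\|S^*(J-Q)S\|\,dE\le C_\Lambda\big(t\,\eta^{1/2}+\ft(Z^2)^{1/2}\big).
\]
Let $\eta\to0$ and then $t\to\infty$. By Lemma \ref{lem:Q}(b), the left-hand side tends to zero with $\eta$. Choose $\eta_n$ so that the integrand tends to zero for almost every $(E,\omega)$, for both signs and for an exhausting sequence of sets $\Lambda$.

By Lemma \ref{lem:HS} and the Birman--Entina theorem, the operators
\[
\one_\Lambda PRP\one_\Lambda,\qquad \eta S^*S,\qquad \eta S^*QS=\pm\tfrac1{2i}\one_\Lambda Q(R-R^*)P\one_\Lambda
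\]
converge for almost every $E$. The last one does not depend on the sign; call its limit $q$. Its matrix elements are $\pi$ times the Poisson integrals of the measures in the statement, so Fatou's theorem identifies $q$.

Finally, $(1-P)R$ converges in norm if $E$ is interior to $I$, and $\eta\|S\|\to0$ because $\eta S^*S$ converges. Hence $g$ exists, and $S$ may be replaced by $R\one_\Lambda$ in $\eta S^*JS$. Fubini's theorem provides the events $\Omega_E$.
\end{proof}

The limits for different $\Lambda$ are compressions of one another. From $\Im R_n=\eta_nR_n^*R_n$, from $\CC R_n\CC=R_n^*$, and from the \emph{two} formulas for $q$, we obtain
\begin{equation}\label{eq:sym}
\rho:=\Im g\ge0,\qquad |\langle f,qf'\rangle|\le C\langle f,\rho f\rangle^{1/2}\langle f',\rho f'\rangle^{1/2},\qquad \CC\rho\,\CC=\rho,\qquad \CC q\,\CC=-q .
\end{equation}

The operator $q$ sees only the absolutely continuous spectrum. This is enough, because the current through a hyperplane that a narrow frequency band can carry is limited by the width of the band.

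\begin{lemma}\label{lem:sing}
If $q=0$ for almost every $(E,\omega)$ and all $\Lambda$, then $Q=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:balance} and density, almost surely all the measures $\langle f,Q\one_{(\cdot)}(H)f'\rangle$ are singular. Taking $f'=Qf$, we see that $\nu_f=\|Q\one_{(\cdot)}(H)f\|^2$ is singular for every $f\in\HH$.

Split $I$ into $L$ disjoint intervals $I_k$ of equal length and put $Q_k=Q\one_{I_k}(H)$. Let
\[
\phi(x)=\min\{(x_1)_+,1\}\prod_{j\ge2}(1-|x_j|/L)_+,\qquad K=J_1[\partial_1\phi].
\]
Then $\int_\G\partial_1\phi=L^{d-1}$, and $K=\one_\Lambda K\one_\Lambda$ for a union $\Lambda$ of at most $CL^{d-1}$ integer translates of $\Box$. By \eqref{eq:comm}, $\|K-i[H,\phi]\|\le C/L$. For $E_k\in I_k$ we have $[H,\phi]=[H-E_k,\phi]$ and $\|(H-E_k)Q_k\|\le C/L$. Since $|\phi|\le1$, it follows that
\begin{equation}\label{eq:norm}
\|Q_kKQ_k\|\le C/L .
\end{equation}

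Let $(f_m)$ be an orthonormal basis of $L^2(\Box;\C^N)$. Its translates form a basis $\mathcal F$ of $L^2(\Lambda;\C^N)$. Fix $k$. Let $n$ be the number of $f\in\mathcal F$ with $\nu_f(I_k)>1/L$, which is finite by Lemma \ref{lem:HS}. Let $\Pi$ project onto the closed span of the remaining vectors. Then $Q_kKQ_k$ differs from $Q_k\Pi K\Pi Q_k$ by an operator of rank at most $2n$. We bound its first $2n$ singular values by \eqref{eq:norm}, and the others by those of $Q_k\Pi K\Pi Q_k$:
\[
\|Q_kKQ_k\|_1\le \frac{Cn}L+C\|Q_k\Pi\|_2^2\le C\sum_{f\in\mathcal F}\min\{1/L,\ \nu_f(I_k)\}.
\]
By stationarity, $L^{d-1}\ft(Q^3J)=\Ex\tr(Q^2KQ)=\sum_k\Ex\tr(QQ_kKQ_k)$. With Lemma \ref{lem:Q}(c) this yields
\[
\ft(Q^4)\le C\,\Ex\sum_m\sum_{k=1}^L\min\{1/L,\ \nu_{f_m}(I_k)\}.
\]
A singular measure is carried, up to arbitrarily small mass, by a compact null set, and such a set meets only $o(L)$ of the intervals. So the inner sum tends to zero as $L\to\infty$. It is bounded by $\nu_{f_m}(I)$, and $\Ex\sum_m\nu_{f_m}(I)=\ft(Q^2)<\infty$. Dominated convergence gives $\ft(Q^4)=0$.
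\end{proof}

\begin{theorem}[Criterion]\label{thm:crit}
Suppose that $q=0$ for almost every $(E,\omega)$, for every window, every direction and all $\Lambda$. Then $H_\omega$ is almost surely sub-ballistic.

More generally, consider a direct integral decomposition of $L^2(\Omega;\HH)$, with separable fibres indexed by $s$, in which all elements of $\mathfrak A$ are decomposable. Then $J_j^t(s)\to0$ strongly for almost every $s$.
\end{theorem}

\begin{proof}
The first assertion is the case $s=\omega$. By Lemma \ref{lem:sing}, $Q=0$. By \eqref{eq:trace}, the projections in Lemma \ref{lem:Q}(a) converge strongly to $P$ on $L^2(\Omega;\HH)$. Along a subsequence they therefore do so in almost every fibre. Together with $\|PJ^tp_n\|\to0$ and continuity in $t$, this shows that $PJ^tP\to0$ strongly in almost every fibre.

Let $\theta$ be smooth and supported in $I$. By \eqref{eq:avg} and Fourier inversion, $\|[\theta(H),J^t]\|\le C_\theta/t$. Hence, in almost every fibre,
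\[
J^t\theta(H)=\theta(H)PJ^tP+O(1/t)\to0\qquad\text{strongly}.
\]
Using countably many windows, we get $J^t\to0$ strongly on the orthogonal complement of $\ker H(s)$.

Let $P_0=\one_{\{0\}}(H)$. In each fibre $J^tP_0\to P_0JP_0$ strongly, by the spectral theorem. Moreover, $P_0[H,\phi]P_0=0$ for bounded Lipschitz $\phi$. Taking truncations of $x_1$ gives $P_0JP_0=0$.
\end{proof}

\section{Transport for lattice problems}\label{sec:lat}

We first illustrate the criterion on the Anderson model, where local modifications have rank one. No moment or regularity condition is imposed, so Bernoulli potentials are included.

\begin{theorem}\label{thm:anderson}
Let $d\ge1$, and let the potential in \eqref{eq:lattice} be i.i.d.\ with a law that is not a point mass. Then $H_\omega$ is almost surely sub-ballistic.
\end{theorem}

\begin{proof}
Fix $E$ and $\Omega_E$ as in Lemma \ref{lem:balance}. By Fubini's theorem, for almost every $\omega\in\Omega_E$ there is $\tilde\omega\in\Omega_E$ with $H_{\tilde\omega}=H_\omega+s\one_{\{0\}}$ and $s\ne0$. We mark the objects belonging to $\tilde\omega$ with a tilde. The resolvent identity gives
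\[
\tilde R_n=R_n(1-s\one_{\{0\}}\tilde R_n),\qquad \tilde R_n^*=R_n^*(1-s\one_{\{0\}}\tilde R_n^*).
\]
The current $J$ does not depend on the potential. So for $\Lambda\ni0$ the two formulas in \eqref{eq:balance} give
\[
\tilde q=(1-s\one_{\{0\}}\tilde g)^*\,q\,(1-s\one_{\{0\}}\tilde g)=(1-s\one_{\{0\}}\tilde g^*)^*\,q\,(1-s\one_{\{0\}}\tilde g^*).
\]
By \eqref{eq:sym}, the Hermitian matrix $q$ is purely imaginary, so $q(0,0)=0$. The $(0,x)$ entry of the last identity therefore reads
\[
\overline{(1-s\tilde g(0,0))}\;q(0,x)=(1-s\tilde g(0,0))\;q(0,x).
\]
The resolvent identity also gives $(1-s\tilde g(0,0))(1+sg(0,0))=1$. Thus $q(0,x)=0$ unless $g(0,0)$ is real. In the latter case $\rho(0,0)=0$, and $q(0,x)=0$ by \eqref{eq:sym}. By stationarity all entries of $q$ vanish almost surely, and Theorem \ref{thm:crit} applies.
\end{proof}

If the potential has a Cauchy component, time reversal symmetry yields a diffusive bound.

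\begin{theorem}\label{thm:lloyd}
Let $d\ge1$ and $\lambda>0$. Let the potential in \eqref{eq:lattice} be $V_0(x)+\lambda\zeta_x$, where $V_0$ is stationary and the $\zeta_x$ are independent standard Cauchy variables, independent of $V_0$. Then for all $t>0$, $E\in\R$ and $\eta>0$,
\[
\Ex\sum_x|x|^2|e^{-itH}(x,0)|^2\le\frac{4d\,t}\lambda,\qquad
\eta^2\,\Ex\sum_x|x|^2\big|(H-E-i\eta)^{-1}(x,0)\big|^2\le\frac{2d}{\lambda^2}.
\]
\end{theorem}

The proof rests on a monotonicity formula for finite matrices. Let $\Lambda$ be a finite set and $\phi\colon\Lambda\to\R$. For a real symmetric matrix $K$ indexed by $\Lambda$, put $R=(K-E-i\eta)^{-1}$ and
\[
\Phi(K,E,\eta)=\eta^2\,\big\|[\phi,R]\big\|_2^2=\eta^2\sum_{x,y}|R_{xy}|^2(\phi_x-\phi_y)^2 .
\]

\begin{lemma}\label{lem:mono}
We have $\Ex\,\Phi(K+\lambda\diag\zeta,E,\eta)\le\Phi(K,E,\eta+\lambda)$.
\end{lemma}

\begin{proof}
The vector $s\zeta$ is distributed as the Cauchy process at time $s$. Its generator is
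\[
\mathcal LF(K)=\sum_w\mathrm{p.v.}\!\int_\R\big(F(K+a\one_{\{w\}})-F(K)\big)\frac{da}{\pi a^2}.
\]
For $\eta$ in a compact subset of $(0,\infty)$, the function $\Phi$ and its derivatives are bounded. Hence the derivative of $s\mapsto\Ex\,\Phi(K+s\diag\zeta,E,\eta+\lambda-s)$ is the expectation of $(\mathcal L-\partial_\eta)\Phi$. We show that this function is non-positive.

Adding $a\one_{\{w\}}$ to $K$ changes $R_{xy}$ by $-aR_{xw}R_{wy}/(1+aR_{ww})$. Since $\Im R_{ww}>0$,
\[
\mathrm{p.v.}\!\int_\R\frac{da}{\pi a(1+aR_{ww})}=-i,\qquad \int_\R\frac{da}{\pi|1+aR_{ww}|^2}=\frac1{\Im R_{ww}} .
\]
The first formula gives $\mathcal LR=iR^2=\partial_\eta R$. The second then gives
\[
(\mathcal L-\partial_\eta)|R_{xy}|^2=\sum_w\frac{|R_{xw}|^2|R_{wy}|^2}{\Im R_{ww}} .
\]
Multiply by $\eta^2\big((\phi_x-\phi_w)-(\phi_y-\phi_w)\big)^2$, expand the square, and sum over $x$ and $y$. We use $R_{wy}=R_{yw}$ and $\eta\sum_y|R_{yw}|^2=\Im R_{ww}$. The two squares contribute $2\Phi/\eta$, which cancels the term produced by differentiating the prefactor $\eta^2$. The cross term remains:
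\[
(\mathcal L-\partial_\eta)\Phi=-2\eta^2\sum_w\frac1{\Im R_{ww}}\Big(\sum_x|R_{xw}|^2(\phi_x-\phi_w)\Big)^2\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lloyd}]
Let $\phi_{mn}$ be the matrix elements of $\phi$ in an eigenbasis of $K$, and let $\delta_{mn}$ be the differences of the eigenvalues. Then
\[
\int_\R\Phi(K,E,\eta)\,dE=\sum_{m,n}|\phi_{mn}|^2\frac{2\pi\eta\,\delta_{mn}^2}{\delta_{mn}^2+4\eta^2}\le\frac{\pi}{2\eta}\big\|[K,\phi]\big\|_2^2 .
\]
Since $4\sin^2(\delta t/2)\le8\delta^2/(\delta^2+4t^{-2})$, we also have
\[
\big\|[\phi,e^{-itK}]\big\|_2^2\le\frac{4t}\pi\int_\R\Phi(K,E,1/t)\,dE .
\]
Finally, $[\phi,R]=R[K,\phi]R$ gives $\Phi(K,E,\eta)\le\eta^{-2}\|[K,\phi]\|_2^2$.

Let $H_\Lambda=K+\lambda\diag\zeta$ be the restriction of $H$ to a cube $\Lambda$, and let $\phi=x_j$. Then $\|[K,\phi]\|_2^2\le2|\Lambda|$. Conditioning on $V_0$ and using Lemma \ref{lem:mono}, we obtain
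\[
\Ex\big\|[x_j,e^{-itH_\Lambda}]\big\|_2^2\le\frac{4t}\lambda|\Lambda|,\qquad \Ex\,\Phi(H_\Lambda,E,\eta)\le\frac2{\lambda^2}|\Lambda| .
\]
Sum over $j$, divide by $|\Lambda|$, and let $\Lambda\uparrow\Z^d$. Stationarity, strong resolvent convergence and Fatou's lemma give the assertions.
\end{proof}

\section{Transport for evolutionary equations}\label{sec:evo}

\subsection{Absence of ballistic transport}

For wave systems a local modification has infinite rank. We recover a perturbation of finite rank in the limit of a small, flat inclusion.

Let $M_1,M_2$ be two values of the coefficient and $W=M_2-M_1$. Let $\Pi(\xi)$ be the orthogonal projection onto $\ker A(\xi)$. Define
\[
\Gamma_i(\xi)=\Pi(\Pi M_i\Pi)^{-1}\Pi,\qquad \PP(\xi)=W(1+\Gamma_1W)^{-1}=W-W\Gamma_2W ,
\]
where $\Pi M_i\Pi$ is inverted on $\ran\Pi$. The two formulas for $\PP$ agree because $\Gamma_1-\Gamma_2=\Gamma_1W\Gamma_2$. The real symmetric matrix $\PP(\xi)$ is the classical polarization tensor of a thin layer with normal $\xi$; see \cite{Mil}.

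\begin{definition}
Let $y\in\R^d$ and $|\xi|=1$. Let $K_n$ be a closed box centred at $y$, with side $n^{-2}$ in the direction $\xi$ and all other sides $n^{-1}$. Measurable sets $S_n$ are \emph{platelets at $(y,\xi)$} if they lie in balls shrinking to $y$ and $|S_n\triangle K_n|=o(|K_n|)$.
\end{definition}

The first assumption says that a typical medium stays typical when we fill a region with the first phase, and also when we then insert a platelet of the second.

\begin{assumption}\label{ass:1}
There is an open ball $B$ such that, for every event $\Omega_0$ of probability one, almost every $\omega$ has the following properties.
\begin{enumerate}
\item[(a)] There are a bounded connected open set $U\supset\overline B$ and $\omega'\in\Omega_0$ such that $M_{\omega'}=M_1$ a.e.\ in $U$ and $M_{\omega'}=M_\omega$ a.e.\ outside $U$.
\item[(b)] For all $y\in B$ and $|\xi|=1$ there are platelets $S_n$ at $(y,\xi)$ and $\omega_n\in\Omega_0$ with $M_{\omega_n}=M_{\omega'}+W\one_{S_n}$ for large $n$.
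\end{enumerate}
\end{assumption}

The second assumption says that every wave is reflected by some platelet. The expression in it is bilinear, not sesquilinear.

\begin{assumption}\label{ass:2}
Let $E\in\R\setminus\{0\}$, and let $u$ be a smooth solution of $A(D)u=EM_1u$ in a ball. If $u(y)^{\mathsf T}\Theta\PP(\xi)u(y)=0$ for all $y$ in the ball and all $|\xi|=1$, then $u=0$.
\end{assumption}

\begin{theorem}\label{thm:wave}
Under Assumptions \ref{ass:1} and \ref{ass:2}, $H_\omega$ is almost surely sub-ballistic. In particular, almost surely, every solution of \eqref{eq:main} with $\eps>0$ and $u(0)\in L^2$ satisfies \eqref{eq:sub}. If moreover $|x|u(0)\in L^2$, then $\int|x|^2|u(t,x)|^2\,dx=o(t^2)$.
\end{theorem}

Before the proof we compute the response of a platelet. Fix $E\ne0$. On $\ran A(k)$ we have $|A(k)v|\ge c|k||v|$. The Schur complement with respect to $\ker A(k)\oplus\ran A(k)$ therefore shows that, for large $|k|$,
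\begin{equation}\label{eq:symbol}
E\,(A(k)-EM_1)^{-1}=-\Gamma_1(k)+O(|k|^{-1}),\qquad |\det(A(k)-EM_1)|\asymp|k|^{\operatorname{rank}A(k)} .
\end{equation}
So the determinant is an elliptic polynomial. By Cramer's rule, solutions of $(A(D)-EM_1)u=f$ in an open set are smooth if $f$ is, and obey interior estimates. They are analytic if $f=0$.

\begin{lemma}\label{lem:plate}
Let $\overline B\subset U\subset\Lambda$ with $U$ open. Let $g$ be a bounded operator on $L^2(\Lambda;\C^N)$ such that $(A(D)-EM_1)gf=f$ in $U$ for all $f$. Let $S_n$ be platelets at $(y,\xi)$ with $y\in B$, and let $u$ be continuous near $y$. If $s_n\in L^2(S_n;\C^N)$ solves
\[
s_n-E\,\one_{S_n}gWs_n=\one_{S_n}u,
\]
then $\|Ws_n-\one_{S_n}\PP(\xi)u(y)\|=o(|S_n|^{1/2})$.
\end{lemma}

\begin{proof}
Fix a large $k_0$. Let $m(k)=(A(k)-EM_1)^{-1}$ for $|k|>k_0$, and $m(k)=0$ otherwise. For $f$ supported in $B$, the function $h=gf-m(D)f$ solves $(A(D)-EM_1)h=\one_{|D|\le k_0}f$ in $U$. By interior estimates, $\one_B(g-m(D))\one_B$ is compact. By \eqref{eq:symbol}, so is $\one_B(Em(D)+\Gamma_1(D))\one_B$. Since $\one_{S_n}\to0$ strongly, it follows that
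\[
\big\|\one_{S_n}(Eg+\Gamma_1(D))\one_{S_n}\big\|\to0 .
\]

The operator $1+\one_{S_n}\Gamma_1(D)W$ on $L^2(S_n;\C^N)$ has the inverse $1-\one_{S_n}\Gamma^{(n)}W$, where
\[
\Gamma^{(n)}=\Pi(D)\big(\Pi(D)(M_1+W\one_{S_n})\Pi(D)\big)^{-1}\Pi(D).
\]
This inverse is bounded uniformly in $n$, because $M_1$ and $M_2$ are positive definite. Hence $1-E\one_{S_n}gW$ has a uniformly bounded inverse for large $n$.

It remains to find an approximate solution. Choose coordinates along the sides of $K_n$, with first axis $\xi$. The normalized density $|\widehat{\one_{K_n}}|^2$ is the law of $(n^2Z_1,nZ_2,\dots,nZ_d)$, where $Z$ is a fixed random vector with a density. Its direction thus concentrates at $\pm\xi$. The symbol $\Gamma_1$ is even, homogeneous of degree zero, and continuous away from the origin. By Plancherel's theorem,
\[
\big\|(\Gamma_1(D)-\Gamma_1(\xi))\one_{S_n}v\big\|=o(|S_n|^{1/2})\qquad(v\in\C^N).
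\]
So $\one_{S_n}(1+\Gamma_1(\xi)W)^{-1}u(y)$ solves the equation for $s_n$ up to an error $o(|S_n|^{1/2})$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
By scaling we may take $\eps=1$. We verify the hypothesis of Theorem \ref{thm:crit}. Fix $E$ and $\Omega_E$ as in Lemma \ref{lem:balance}. In this proof we multiply $g$, $q$ and $\rho$ by $M^{-1/2}$ on both sides and keep their names. With $z_n=E+i\eta_n$ and $G_n=(A(D)-z_nM)^{-1}$, this means
\[
g=\lim_n\one_\Lambda G_n\one_\Lambda,\qquad q=\lim_n\eta_n\one_\Lambda G_n^*A_1G_n\one_\Lambda=\lim_n\eta_n\one_\Lambda G_nA_1G_n^*\one_\Lambda .
\]
The relations \eqref{eq:sym} remain valid. If $\Lambda$ is an open ball, then $gf$ and $g^*f$ both solve $(A(D)-EM)u=f$ in $\Lambda$.

\emph{Step 1: comparison of two media.} Suppose that $M$ and $\tilde M=M+\Delta$ both come from $\Omega_E$, and that $\Delta$ is supported in $\Lambda$. Then $\tilde G_n=G_n(1+z_n\Delta\tilde G_n)$, and likewise at $\bar z_n$. Passing to the limit gives
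\begin{gather}
\tilde g=g+Eg\Delta\tilde g,\qquad \tilde g^*=g^*+Eg^*\Delta\tilde g^*,\label{eq:LS}\\
\tilde q=(1+E\Delta\tilde g)^*\,q\,(1+E\Delta\tilde g)=(1+E\Delta\tilde g^*)^*\,q\,(1+E\Delta\tilde g^*).\label{eq:key}
\end{gather}

\emph{Step 2: insertion of a platelet.} Let $\omega\in\Omega_E$ have the properties in Assumption \ref{ass:1} for $\Omega_0=\Omega_E$. Let $\Lambda$ be any open ball containing $U$. From now on $g$, $q$ and $\rho$ belong to $\omega'$.

Let $\mathfrak h$ be the closure of $\ran\rho$. Its elements solve $A(D)u=EM_1u$ in $U$. They are therefore analytic in $U$ and satisfy $\sup_B|u|\le C\|u\|$. By \eqref{eq:sym},
\[
q=\rho^{1/2}\,\hat q\,\rho^{1/2}
\]
for a unique bounded self-adjoint operator $\hat q$ on $\mathfrak h$, and $\CC\hat q\,\CC=-\hat q$.

Fix $y\in B$ and $|\xi|=1$, and put $\beta(u,u')=\langle u(y),\PP(\xi)u'(y)\rangle_{\C^N}$. Apply Step 1 to $\omega'$ and $\omega_n$, so that $\Delta=W\one_{S_n}$. For $f\in C_c^\infty(\Lambda;\C^N)$, the functions $gf$ and $g^*f$ are smooth in $U$. By \eqref{eq:LS} and Lemma \ref{lem:plate},
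\[
\Delta\tilde gf=\one_{S_n}\PP(\xi)(gf)(y)+o(|S_n|^{1/2})\qquad\text{in }L^2,
\]
and the same holds with $\tilde g^*$ and $g^*$.

Test the second equality in \eqref{eq:key} with two such functions $f,f'$. The terms without $\Delta$ cancel. The terms quadratic in $\Delta$ are $O(|S_n|^{3/2})$, since $\|\one_{S_n}q\|\le C|S_n|^{1/2}$. Dividing by $E|S_n|$ and letting $n\to\infty$, we find
\[
\beta(gf,qf')+\beta(qf,gf')=\beta(g^*f,qf')+\beta(qf,g^*f').
\]
As $g-g^*=2i\rho$, this says
\begin{equation}\label{eq:commute}
\beta(\rho f,qf')=\beta(qf,\rho f').
\end{equation}

\emph{Step 3: time reversal.} Define a bounded operator $\hat\beta$ on $\mathfrak h$ by $\langle\psi,\hat\beta\psi'\rangle=\beta(\rho^{1/2}\psi,\rho^{1/2}\psi')$. The vectors $\rho^{1/2}f$ are dense in $\mathfrak h$, so \eqref{eq:commute} means that $\hat\beta$ commutes with $\hat q$. Hence $\hat\beta$ preserves the spectral subspaces $\mathfrak h_+$ and $\mathfrak h_-$ of $\hat q$ for $(0,\infty)$ and $(-\infty,0)$. The map $\CC$ exchanges these orthogonal subspaces and commutes with $\rho^{1/2}$. For $\psi\in\mathfrak h_\pm$ and $u=\rho^{1/2}\psi$ we conclude that
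\[
0=\langle\CC\psi,\hat\beta\psi\rangle=u(y)^{\mathsf T}\Theta\PP(\xi)u(y).
\]
This holds for all $y\in B$ and all $\xi$. By Assumption \ref{ass:2}, $u=0$ in $B$. By analyticity, $u=0$ in the connected set $U$. Since $\ran\hat q\subset\mathfrak h_+\oplus\mathfrak h_-$, we obtain $\one_Uq=0$, and thus $q\one_U=0$.

\emph{Step 4: return to the original medium.} Apply \eqref{eq:key} to $\omega'$ and $\omega$. Now $\Delta$ is supported in $U$, so $1+E\Delta\tilde g$ maps functions supported in $U$ to functions supported in $U$. Hence $q_\omega\one_B=0$. This holds almost surely and for all large $\Lambda$. By stationarity it also holds for all rational translates of $B$. Therefore $q_\omega=0$ almost surely.
\end{proof}

\subsection{Application to high-frequency homogenization}

The stochastic unfolding operator, as used in \cite{NVW}, is the unitary map
\[
(\mathcal T_\eps u)(x,\omega)=u(x,\tau_{-x/\eps}\omega)\qquad\text{on }L^2(\R^d\times\Omega;\C^N).
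\]
Let $D_\omega$ be the vector of commuting self-adjoint generators of the group $\psi\mapsto\psi\circ\tau_x$ on $L^2(\Omega)$. For $k\in\R^d$, define on $L^2(\Omega;\C^N)$ the cell operator and its propagator
\[
H(k)=M^{-1/2}A(k+D_\omega)M^{-1/2},\qquad \mathcal S_k(t)=M^{-1/2}e^{-itH(k)}M^{1/2}.
\]
On functions of $(x,\omega)$ they act with the macroscopic variable $x$ frozen.

\begin{theorem}\label{thm:hom}
Let Assumptions \ref{ass:1} and \ref{ass:2} hold. For almost every $k\in\R^d$ the following is true. Let $u_0\in L^2(\R^d\times\Omega;\C^N)$, and let $u_\eps$ solve \eqref{eq:main} with $u_\eps(0)=e^{ik\cdot x/\eps}\,\mathcal T_\eps^{-1}u_0$. Then for every $t_0>0$,
\[
\sup_{0\le t\le t_0}\big\|e^{-ik\cdot x/\eps}\,\mathcal T_\eps u_\eps(t)-\mathcal S_k(t/\eps)u_0\big\|_{L^2(\R^d\times\Omega)}\to0\qquad\text{as }\eps\to0 .
\]
In particular, the mean energy density $\Ex[u_\eps^*M(\tau_{x/\eps}\omega)u_\eps](t,\cdot)$ converges in $L^1(\R^d)$ to $\Ex[u_0^*Mu_0]$, uniformly in $t\in[0,t_0]$.
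\end{theorem}

\begin{proof}
After conjugation by $\mathcal T_1$, covariant operators commute with translations in $x$. The Fourier transform in $x$ therefore decomposes all of $\mathfrak A$. The fibres of $H$ are $H(k)=H(0)+\sum_jk_jJ_j$. Fix a countable dense set of $\psi\in L^2(\Omega;\C^N)$, and consider the bounded functions
\[
h_{\psi,n}(k)=\sup_{t\ge n}\sum_j\|J_j^t(k)\psi\|^2 .
\]
The hypothesis of Theorem \ref{thm:crit} was verified in the previous proof. So for almost every $k$ we have $h_{\psi,n}(k)\to0$ as $n\to\infty$, for each of these $\psi$. Fix such a $k$ that is also a Lebesgue point of all the $h_{\psi,n}$.

The Fourier transform of $e^{-ik\cdot x/\eps}\mathcal T_\eps u_\eps(t)$ is $\mathcal S_{k+\eps\xi}(t/\eps)\hat u_0(\xi)$. All propagators are uniformly bounded. By density we may thus assume $\hat u_0(\xi)=\chi(\xi)M^{-1/2}\psi$, with $\chi$ bounded and compactly supported. Duhamel's formula gives
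\[
\partial_{k_j}e^{-itH(k)}=-it\,e^{-itH(k)}J_j^t(k).
\]
Integrate this along the segment from $k$ to $k+\eps\xi$, and treat $t/\eps<n$ and $t/\eps\ge n$ separately. For $t\le t_0$ and $\xi$ in the support of $\chi$, we obtain
\[
\big\|\big(e^{-itH(k+\eps\xi)/\eps}-e^{-itH(k)/\eps}\big)\psi\big\|^2\le C\eps^2n^2+C\int_0^1h_{\psi,n}(k+s\eps\xi)\,ds .
\]
After integration against $|\chi(\xi)|^2\,d\xi$, the upper limit of the right-hand side as $\eps\to0$ is at most $Ch_{\psi,n}(k)$. Letting $n\to\infty$ proves the first claim. The second follows because $\mathcal S_k(t)$ preserves $\Ex[u^*Mu]$ at each $x$.
\end{proof}

\begin{remark}
An exceptional set of wave vectors is necessary. At $k=0$, data with values in $\ker A(D_\omega)$ are fixed by $\mathcal S_0(t)$, whereas the solution follows the classical homogenized system. We do not know whether there are other exceptional wave vectors, or whether the conclusion holds at $k=0$ for data that are $M$-orthogonal to this kernel.
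\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Examples of random media}\label{sec:media}

We consider two standard two-phase media built on a Poisson process of arbitrary positive intensity. In the \emph{Boolean model}, $M=M_1$ on the union of the open unit balls around the points, and $M=M_2$ elsewhere. In the \emph{Voronoi model}, the points carry i.i.d.\ marks in $\{1,2\}$, both of positive probability, and $M=M_i$ on the cells with mark $i$.

\begin{lemma}
Both models satisfy Assumption \ref{ass:1}.
\end{lemma}

\begin{proof}
Write $B_r$ for the open ball of radius $r$ about the origin, and take $B=B_{1/2}$. We use three operations: deleting the points in a ball, changing finitely many marks, and adding finitely many points with absolutely continuous positions. Each produces a law that is absolutely continuous with respect to the original one; for the last this is Mecke's formula \cite{LP}. By Fubini's theorem, for almost every $\omega$ the configurations below lie in $\Omega_0$ for almost every successive choice of the added points. The conditions we impose on these points are open, so such choices exist.

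\emph{Boolean model.} Delete the points in $B_2$. Add finitely many points of $B_4\setminus\overline{B_2}$ whose unit balls cover $\overline{B_4}\setminus B_2$. Let $U$ be the union of $B_4$ and these balls. The medium now equals $M_\omega$ outside $U$, $M_1$ in $U\setminus B_2$, and $M_2$ in $B_1$. Adding further points of $B_3$ whose balls cover $\overline{B_2}$ gives $\omega'$.

To obtain $\omega_n$ we choose these further points differently. Since $K_n$ is convex, each point outside $K_n$ lies in an open unit ball at positive distance from $K_n$. Finitely many such balls, with centres in $B_3$, cover the points of $\overline{B_2}$ at distance at least $n^{-3}$ from $K_n$. The part $S_n$ of $U$ that remains uncovered contains $K_n$ and lies in its $n^{-3}$-neighbourhood.

\emph{Voronoi model.} Give the mark $1$ to the finitely many cells that meet $B_5$. Add points of $B_4\setminus\overline{B_2}$ with mark $1$ that form a $\frac1{10}$-net of this shell. Let $U$ be the union of $B_5$ and the interiors of the re-marked and the new cells. These cells are bounded and convex and meet $B_5$, so $U$ is bounded and connected. The medium equals $M_1$ in $U$ and is unchanged outside $U$.

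Because of the net, the cell of any point in $B_2$ lies in $B_4$, and only points in $B_5$ have cells that meet $B_4$. Deleting the points in $B_2$ therefore does not change the medium; this gives $\omega'$. Now add $y$ with mark $2$, and its $2d$ reflections in the faces of $K_n$ with mark $1$. The cell of $y$ is then $K_n$. A sufficiently small perturbation of these $2d+1$ points gives $\omega_n$.
\end{proof}

\subsection{Maxwell's equations}

In this subsection and the next, $u=(v,w)$ and $\Theta u=(v,-w)$. The phases are isotropic, $M_iu=(a_iv,b_iw)$ with $a_i,b_i>0$, and we assume only that $(a_1,b_1)\ne(a_2,b_2)$. We write $[a]=a_2-a_1$ and $[b]=b_2-b_1$. A dot denotes the bilinear product.

For \eqref{eq:maxwell} we have $A(\xi)u=(-\xi\times w,\ \xi\times v)$, which has rank four.

\begin{corollary}\label{cor:maxwell}
The conclusions of Theorems \ref{thm:wave} and \ref{thm:hom} hold for Maxwell's equations in both media of Section \ref{sec:media}.
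\end{corollary}

\begin{proof}
We verify Assumption \ref{ass:2}. The kernel of $A(\xi)$ consists of the pairs of vectors parallel to $\xi$. With $\alpha=[a]^2/a_2$ and $\gamma=[b]^2/b_2$,
\[
u^{\mathsf T}\Theta\PP(\xi)u=[a]\,v\cdot v-[b]\,w\cdot w-\alpha(\xi\cdot v)^2+\gamma(\xi\cdot w)^2 .
\]
If this vanishes for all unit vectors $\xi$, then $\alpha\,v\otimes v-\gamma\,w\otimes w$ is a multiple of the identity. Its rank is at most two, so it is zero. Hence $\sqrt\alpha\,v=\pm\sqrt\gamma\,w$ at every point. The equation for $u$ reads
\[
-D\times w=Ea_1v,\qquad D\times v=Eb_1w .
\]
If one of the fields vanishes identically, so does the other. This settles the cases $\alpha=0$ and $\gamma=0$. Otherwise, on a ball where $v\ne0$ we have $w=cv$ with a \emph{real} constant $c$. The equation then gives $(a_1+c^2b_1)v=0$, a contradiction.
\end{proof}

\subsection{The wave equation}

The acoustic system is
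\[
a\,\partial_tv+\dive w=0,\qquad b\,\partial_tw+\nabla v=0 ,
\]
so that $a\,\partial_t^2v=\dive(b^{-1}\nabla v)$. Here $A(\xi)u=(\xi\cdot w,\ v\xi)$ has rank two.

\begin{corollary}
For $d\ge2$, the conclusions of Theorems \ref{thm:wave} and \ref{thm:hom} hold for the acoustic system in both media of Section \ref{sec:media}.
\end{corollary}

\begin{proof}
Since $\ker A(\xi)=\{(0,w):\xi\cdot w=0\}$, we have
\[
u^{\mathsf T}\Theta\PP(\xi)u=[a]\,v^2-[b]\,w\cdot w+\frac{[b]^2}{b_2}\big(w\cdot w-(\xi\cdot w)^2\big).
\]
Suppose that this vanishes in a ball for all unit vectors $\xi$. If $[b]\ne0$, then $w\otimes w$ is a multiple of the identity, so $w=0$ because $d\ge2$. If $[b]=0$, then $[a]\ne0$ and $v=0$. In either case the equations $D\cdot w=Ea_1v$ and $Dv=Eb_1w$ give $u=0$. So Assumption \ref{ass:2} holds.
\end{proof}

\begin{remark}
Neither assumption can be dropped from Theorem \ref{thm:wave}. Periodic media violate Assumption \ref{ass:1} and carry ballistic waves. For $d=1$ and $a=b$, the change of variable $x\mapsto\int_0^xa$ turns the acoustic system into the free one, so transport is ballistic in both random models. There Assumption \ref{ass:2} fails for the solution $v=w=e^{iEa_1x}$.
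\end{remark}

\begin{remark}
Theorems \ref{thm:anderson} and \ref{thm:wave} give no rate. The diffusive upper bound is proved here only for potentials with a Cauchy component, and we prove no lower bound on transport. Assumption \ref{ass:1} does not cover continuum checkerboards, whose modifications have a smallest size.
\end{remark}

\end{document}
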